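# The critical exponent of elasticity for a plate containing a cloud of voids

Claude

*Autonomous unpublished manuscript*

## Abstract

The paper addresses the loss of stiffness of a perforated elastic plate whose voids are about to disconnect it. The voids are circular and centred on a triangular lattice, and one third of them have independent random radii. It is proved that the effective elasticity tensor lies between two constant multiples of $(p-p_c)^{31/6}$, where $p_c$ is the percolation threshold. This is the exponent suggested by the heuristic theory of "Swiss cheese" media. The Kantor–Webman bound is also proved. The exponent is shown to depend on the law of the radii, and the elastic moduli are shown to vanish faster than the conductivity.

## 1 Introduction

Solids containing many traction-free voids were studied by Maz'ya, Movchan and Nieves [1], in the regime where the voids are small compared with their spacing and interact through dipole fields. Dilute expansions of effective coefficients in random media are justified in [2]. The present paper concerns the opposite regime, in which the voids nearly touch and the solid is close to falling apart.

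De Gennes [3] proposed that the elastic moduli should vanish at the percolation threshold with the same exponent as the conductivity. Kantor and Webman [4] argued instead that the response is governed by bending. For planar lattice models they obtained, heuristically, the lower bound $2\nu+1=11/3$ for the elastic exponent, where $\nu=4/3$ is the exponent of the correlation length. Simulations give about $3.96$ [5].

Halperin, Feng and Sen [6, 7] observed that circular voids leave arbitrarily thin ligaments, and that a ligament of width $w$ has bending stiffness of order $w^{5/2}$. Their estimate raises the bound to $2\nu+5/2=31/6$. Scaling arguments for conductivity [8, 9] suggest that estimates of this type are exact once they exceed the lattice value. Experiments on perforated sheets give an exponent close to $5$ [10].

The rigorous theory has concentrated on the scalar problem. It includes exponent inequalities [11], smoothness of the conductivity above the threshold [12], and recent work on the critical exponents in high dimensions [13]. I know of no earlier proof of the Kantor–Webman bound, or of an exact critical exponent for elastic moduli.

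Let the plane be tiled by regular hexagons $H_x$ of side $1$, whose centres $x$ form a triangular lattice $\mathbb T$. A closed disc of radius $1/3$ is removed at every vertex of the tiling, and a closed disc of radius $2/3-w_x$ is removed at every centre $x$. The remaining solid is denoted by $\Omega$.

Let $U_x$, $x\in\mathbb T$, be independent labels, uniform on $[0,1]$, and let $p\in[0,1]$. It is assumed that $w_x=W_p(U_x)$, where $W_p$ is measurable, $|W_p|\le 1/10$, and

$$
W_p(U)<0\quad\text{for }U>p,\qquad c_1(p-U)^a\le W_p(U)\le c_2(p-U)^a\quad\text{for }U<p. \tag{1.1}
$$

Here $a\ge0$ and $c_1,c_2>0$ are fixed. The principal example is $w_x=(p-U_x)/10$, for which $a=1$. In this example the radii are uniformly distributed, and varying $p$ shifts their mean.

The material has a positive definite elasticity tensor $A$, which may be anisotropic, and $e(u)$ is the strain of a displacement $u$. For a symmetric matrix $\xi$ and $Q_M=(-M,M)^2$, put

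$$
\mu_M(\xi)=\inf\Big\{\int_{\Omega\cap Q_M}Ae(u)\cdot e(u)\,dx:\ u-\xi x\in H^1_0(Q_M;\mathbb R^2)\Big\}. \tag{1.2}
$$

This is the mixed problem with prescribed outer displacement and traction-free voids. By the subadditive ergodic theorem [14], $\mu_M(\xi)/|Q_M|$ converges almost surely and in mean to a deterministic quadratic form $A_p\xi\cdot\xi$. The tensor $A_p$ is the effective elasticity tensor. For $p\le1/2$ all components of $\Omega$ are almost surely bounded.

The estimates for $A_p$ depend on three objects:

1. the bending response of a single ligament;
2. circuits in the solid that use thin ligaments as sparingly as possible;
3. chains of clusters of voids, in which neighbouring clusters are separated by three thin ligaments far from being collinear.

The **main result** is the following theorem.

**Theorem 1.** *Let (1.1) hold, let $1/2<p\le1$, and put $\varepsilon=p-1/2$. Then, for all symmetric $\xi$,*

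$$
c\,\varepsilon^{\frac83+\max\{\frac{5a}2,\frac{12}5\}}|\xi|^2\le A_p\xi\cdot\xi\le C\,\varepsilon^{\frac83+\max\{\frac{5a}2,1\}}|\xi|^2, \tag{1.3}
$$

*where $c,C>0$ depend only on $A,a,c_1,c_2$. In particular, if $a=1$, then*

$$
c\,(p-\tfrac12)^{31/6}|\xi|^2\le A_p\xi\cdot\xi\le C\,(p-\tfrac12)^{31/6}|\xi|^2. \tag{1.4}
$$

For every $a\ge24/25$ the critical exponent is therefore exactly $8/3+5a/2$. For every $a\ge 0$ the upper estimate contains the Kantor–Webman bound $A_p\le C\varepsilon^{11/3}$.

The paper is arranged as follows. Section 2 introduces the notations and the results quoted from percolation theory. Section 3 treats a single ligament, and Section 4 describes a meso-scale lattice of blocks. The lower and upper estimates in (1.3) are proved in Sections 5 and 6. Section 7 gives two consequences, and Section 8 contains concluding remarks. Two probabilistic estimates used in Section 6 are proved in Appendices A and B.

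## 2 Geometry of the perforated plate and main notations

The letters $c,C$ denote positive constants independent of $p$ and $M$. Two sites of $\mathbb T$ are neighbours if their tiles share a side. A site is *$q$-open* if $U_x\le q$, and *$q$-closed* otherwise. When $q=p$ it is simply called open or closed.

An open tile contains six ligaments of width $w_x$, one between the central void and each vertex void. In a closed tile the central void overlaps all six vertex voids. A central void always stays at distance more than $0.09$ from the boundary of its tile. The connectivity of $\Omega$ is thus that of site percolation on $\mathbb T$.

For a length $n\ge100$ and $z\in\mathbb Z^2$, define

$$
B_z(\theta)=\{x:|x-nz|_\infty\le\theta n\},
$$

$$
F_z=\{x:0.6n\le|x-nz|_\infty\le0.9n\},\qquad F_z^0=\{x:0.7n\le|x-nz|_\infty\le0.8n\}.
$$

A *circuit in $F_z$* always means a simple cycle of sites of $F_z$ that surrounds $nz$.

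A path *crosses* the annulus $\{y:r\le|y-x|\le R\}$, $r\ge1$, if it lies in the annulus and comes within distance $2$ of both boundary circles. Let $\mathcal F_t(x;r,R)$ be the event that there are four disjoint crossings which, in cyclic order, are alternately $(1/2+t)$-open and $(1/2-t)$-closed. If $R<10r$, it is defined to be the sure event.

The following known estimates will be used. In (P2)–(P4), $K\ge1$ is arbitrary, $t>0$ and $R\le Kt^{-4/3}$.

**(P1)** For $0<t\le1/4$, the set $F_z^0$ contains a $(1/2+t)$-open circuit with probability at least $1-C\exp(-cnt^{4/3})$. The same holds for $(1/2-t)$-closed circuits.

**(P2)** $\mathbb P(\mathcal F_t(x;r,R))\le C_K(r/R)^{5/4}$.

**(P3)** There is $\beta>1/10$ such that the annulus has a $(1/2+t)$-open crossing with probability at most $C_K(r/R)^\beta$.

**(P4)** The annulus has two disjoint $(1/2+t)$-open crossings and a $(1/2+t)$-closed crossing with probability at most $C_K(r/R)^{2/3}$.

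The critical three-arm and four-arm exponents $2/3$ and $5/4$ are due to Smirnov and Werner [15]. Du, Gao, Li and Zhuang [16] proved that these power laws hold up to constants. By Kesten's scaling relation [17, 18], the correlation length at $1/2\pm t$ is therefore comparable with $t^{-4/3}$.

Statement (P1) is the exponential decay above that length, and (P3), (P4) follow from the stability of arm probabilities below it [17, 18]. In (P3) any $\beta<5/48$ may be taken [19]. Statement (P2), in which the two colours are read at different levels, is the near-critical stability estimate of Garban, Pete and Schramm [20, 21]; see also [22] for the square lattice. The BK inequality and planar duality are used as in [18].

## 3 Model problems for a single ligament

For a side $S$ of a tile, the disc of radius $1/20$ about the midpoint of $S$ lies in $\Omega$. Given a displacement $u$, let $r_S$ be its $L^2$ projection, on that disc, onto the infinitesimal rigid motions.

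**Lemma 1.** *If $S,S'$ are sides of an open tile $H_x$, then*

$$
|(r_S-r_{S'})(x)|+|\nabla(r_S-r_{S'})|\le Cw_x^{-5/4}\|e(u)\|_{L^2(\Omega\cap\{|y-x|<2\})}. \tag{3.1}
$$

*Proof.* It suffices to treat two sides with a common vertex. Put $w=w_x$, and join their midpoints by a curve of bounded length through the middle of the ligament. If $s$ is arclength measured from the narrowest point, the distance from the curve to the voids is comparable with $w+s^2$.

Place along the curve a chain of discs $B_0,\dots,B_k\subset\Omega$, beginning and ending with the two discs defined above. The radius $\rho_i$ of $B_i$ is taken comparable with $w+s^2$ at its centre, and consecutive centres are a small fixed fraction of the radius apart. The chain has bounded overlap, and

$$
k\le C\int_{\mathbb R}\frac{ds}{w+s^2}\le Cw^{-1/2},\qquad \sum_i\rho_i^{-2}\le C\int_{\mathbb R}\frac{ds}{(w+s^2)^3}\le Cw^{-5/2}. \tag{3.2}
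$$

Let $r_i$ be the rigid projection of $u$ on $B_i$. Korn's inequality gives $\|u-r_i\|_{L^2(B_i)}\le C\rho_i\|e(u)\|_{L^2(B_i)}$. Comparing $r_i$ and $r_{i+1}$ on $B_i\cap B_{i+1}$, we obtain

$$
|(r_i-r_{i+1})(x)|+|\nabla(r_i-r_{i+1})|\le C\rho_i^{-1}\|e(u)\|_{L^2(B_i\cup B_{i+1})}.
$$

Summation, the Cauchy inequality and (3.2) yield (3.1). $\square$

The second model problem concerns an Airy stress function. Let $\varphi\in H^2$ satisfy $\nabla^2\varphi=0$ in the voids. Then $\varphi$ is affine on each void, and overlapping voids carry the same affine function. For a connected set $f$ of closed sites, there is consequently one affine function $\lambda_f$ for all the central and vertex voids of its tiles.

**Lemma 2.** *Let $x$ be open. Let $f,g$ be connected sets of closed sites containing neighbours $y,y'$ of $x$, respectively, where $y,y'$ are distinct and not opposite to each other. Then there is a point $h$, with $|h-x|\le2$, such that*

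$$
|(\lambda_f-\lambda_g)(h)|\le Cw_x^{5/4}\|\nabla^2\varphi\|_{L^2(H_x)}. \tag{3.3}
$$

*Proof.* Put $w=w_x$. Let $\lambda_x$ and $\lambda_v$ be the affine functions on the central void and on the void at a vertex $v$ of $H_x$. Let $h_v$ be the midpoint of the gap between these voids. Use coordinates $(t,s)$ with origin $h_v$ and with the $t$-axis directed from $x$ to $v$.

For $|s|\le\sqrt w/4$, the points $(-w,s)$ and $(w,s)$ lie inside the two voids. Integration by parts gives

$$
(\lambda_x-\lambda_v)(0,s)=\int_{-w}^wt\,\partial_t^2\varphi(t,s)\,dt.
$$

The average of the left-hand side over $|s|\le\sqrt w/4$ is its value at $h_v$. The Cauchy inequality therefore gives

$$
|(\lambda_x-\lambda_v)(h_v)|\le Cw^{5/4}\|\nabla^2\varphi\|_{L^2(H_x)}. \tag{3.4}
$$

At both ends $v_1,v_2$ of the side shared by $H_x$ and $H_y$, we have $\lambda_{v_i}=\lambda_f$. Hence $\lambda_x-\lambda_f$ satisfies the bound (3.4) at every point of the line through $h_{v_1},h_{v_2}$ that is within distance $2$ of $x$. The same is true of $\lambda_x-\lambda_g$ on the line associated with $y'$.

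These lines are parallel to the two shared sides, which are not parallel to each other. They meet at a point $h$ with $|h-x|\le2$, and (3.3) follows. $\square$

Mechanically, (3.3) says that the tile acts as a hinge at $h$, which transmits only a small bending moment.

## 4 The meso-scale lattice of blocks

If $z,z'$ are nearest neighbours in $\mathbb Z^2$, then any circuit in $F_z$ and any circuit in $F_{z'}$ have a common site. Indeed, their interiors overlap and neither contains the other.

The next lemma shows that a site which cannot be bypassed has four arms.

**Lemma 3.** *Let $\gamma$ be a circuit in $F_z$, let $x\in\gamma$, and let $O\subset F_z$ be a set of sites with $x\notin O$. Suppose that $(\gamma\setminus\{x\})\cup O$ contains no circuit. Then, for $10\le R\le n/2$, the annulus $\{1\le|y-x|\le R\}$ has four disjoint crossings in alternating order: two arcs of $\gamma$, and two paths avoiding $\gamma\cup O$. One of the latter lies inside $\gamma$ and the other outside.*

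*Proof.* By planar duality, the site nearest to $nz$ is joined to infinity by a self-avoiding path that avoids $(\gamma\setminus\{x\})\cup O$. This path must meet $\gamma$, so it does so exactly at $x$. Its two halves, and the two arcs of $\gamma$ leaving $x$, give the required crossings. $\square$

In Sections 5 and 6, each block $z$ will be declared *good* or *bad* according to the labels in $B_z(2)$.

**Lemma 4.** *There is an absolute constant $\alpha>0$ with the following property. If every block is bad with probability at most $\alpha$, then there are random good blocks $\pi(z)$ and random integers $D_z\ge1$ such that:*

(i) *for $i=1,2$, the blocks $\pi(z)$ and $\pi(z+e_i)$ are joined by a self-avoiding nearest-neighbour path of good blocks in $\{y:|y-z|_\infty\le D_z\}$;*

(ii) *$\mathbb P(D_z>k)\le Ce^{-ck}$;*

(iii) *for every finite $\Lambda\subset\mathbb Z^2$, the weights $m_y=\sum_{z\in\Lambda}D_z\mathbf 1_{\{|y-z|_\infty\le D_z\}}$ satisfy*

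$$
\mathbb E\sum_ym_y^2\le C|\Lambda|. \tag{4.1}
$$

*The constants are absolute.*

*Proof.* Any $k$ blocks are all bad with probability at most $\alpha^{k/81}$, since at least $k/81$ of them are at mutual distance greater than $4$. For small $\alpha$, the Peierls argument shows that both of the following hold, except with probability $Ce^{-ck}$:

- the set $\{k\le|y-z|_\infty\le2k\}$ contains a circuit of good blocks around $z$;
- an infinite cluster of good blocks comes within distance $k/4$ of $z$.

Let $D_z=2k$ for the least such $k\ge4$. Let $\pi(z)$ be a block nearest to $z$, in the maximum norm, that belongs to an infinite good cluster. Both $\pi(z)$ and $\pi(z+e_i)$ lie inside the circuit and are connected to it. This proves (i) and (ii).

By (ii) and Minkowski's inequality, $(\mathbb Em_y^2)^{1/2}\le C\sum_{z\in\Lambda}e^{-c|y-z|}$. Young's inequality for convolutions gives (4.1). $\square$

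In the energy estimates we take $M=Nn$ and let $N\to\infty$, with $p$ and $n$ fixed. Put $d=\lceil\log^2N\rceil$, and let $\mathcal H$ be the event that $D_z\le d$ for all $|z|_\infty\le2N$. By (ii), $\mathbb P(\mathcal H)\to1$.

## 5 Lower estimate for the energy

### 5.1 Circuits of small compliance

That transport is controlled by the weakest links of a best path is the idea of critical path analysis [23]. Here it is implemented on all scales at once, by an ordering similar to the one that defines paths in a minimal spanning tree.

**Lemma 5.** *Let $\kappa\ge12/5$. There are constants $K,K'$ such that, for $n=K\varepsilon^{-4/3}$, the set $F_z$ contains with probability at least $1-\alpha$ an open circuit $\gamma$ satisfying*

$$
\sum_{x\in\gamma}(p-U_x)^{-\kappa}\le K'\varepsilon^{-\kappa}. \tag{5.1}
$$

*Proof.* Put $\delta_j=2^{j-1}\varepsilon$ and $\ell_j=\delta_j^{-4/3}$, for those $j\ge0$ with $\delta_j\le1$. A site is of *class $j$* if $\delta_j\le p-U_x<2\delta_j$.

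Choose $K\ge100$ so large that, by (P1), $F_z^0$ contains a $(1/2+\varepsilon/2)$-open circuit with probability at least $1-\alpha/2$. Then $\sum_j\ell_j\le n/10$. Let $F^{(0)}=F_z^0$, and let $F^{(j+1)}$ be the closed $\ell_j$-neighbourhood of $F^{(j)}$. All these sets lie in $F_z$.

A site is *admissible* if, for some $j$, it is of class $j$ and lies in $F^{(j)}$. Any $(1/2+\varepsilon/2)$-open circuit in $F_z^0$ consists of admissible sites. Among the admissible circuits, choose $\gamma$ so as to minimise the number of sites of class $0$, then the number of class $1$, and so on. If there is no admissible circuit, put $\gamma=\varnothing$.

Let $x\in\gamma$ be of class $j$, and let $O$ consist of the sites of class greater than $j$ within distance $\ell_j$ of $x$. These sites are admissible. A circuit in $(\gamma\setminus\{x\})\cup O$ would have fewer sites of class $j$ than $\gamma$, and no more of any lower class. Hence no such circuit exists, and Lemma 3 applies.

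The arcs of $\gamma$ have labels at most $1/2+\varepsilon/2$. The other two crossings have labels greater than $p-2\delta_j$. Thus three independent events occur:

- $x$ is of class $j$;
- $\mathcal F_{2\delta_j}(x;1,\ell_j)$ holds;
- the annulus $\{2\ell_j\le|y-x|\le n/2\}$ has two disjoint open crossings.

By (P2), (P3) and the BK inequality, their joint probability is at most

$$
C\delta_j\ell_j^{-5/4}(\ell_j/n)^{2\beta}=C\ell_j^{-2}(\ell_j/n)^{2\beta}.
$$

The expected number of sites of class $j$ on $\gamma$ is therefore at most

$$
C(n/\ell_j)^{2-2\beta}\le C2^{jb},\qquad b=\tfrac43(2-2\beta)<\tfrac{12}5.
$$

It follows that

$$
\mathbb E\sum_{x\in\gamma}(p-U_x)^{-\kappa}\le C\varepsilon^{-\kappa}\sum_{j\ge0}2^{j(b-\kappa)}\le C\varepsilon^{-\kappa}.
$$

Markov's inequality completes the proof. $\square$

### 5.2 Estimate for the energy in terms of the circuits

**Lemma 6.** *Suppose that each $F_z$ contains, with probability at least $1-\alpha$, an open circuit $\gamma_z$ with $\sum_{x\in\gamma_z}w_x^{-5/2}\le\mathcal R$. Then $A_p\xi\cdot\xi\ge c\,\mathcal R^{-1}n^{-2}|\xi|^2$.*

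*Proof.* Call $z$ good if such a circuit exists. Let $u$ be admissible in (1.2), and extend it by $\xi x$ outside $Q_M$. Put

$$
E_y=\|e(u)\|_{L^2(\Omega\cap B_y(2))},\qquad \|r\|_z=|\nabla r|+n^{-1}|r(nz)|.
$$

For each good $z$, let $r^z=r_S$ for one side $S$ of a tile of $\gamma_z$. The circuits of neighbouring good blocks $z,z'$ have a common site. Applying Lemma 1 along them, and then the Cauchy inequality, we obtain

$$
\|r^z-r^{z'}\|_z\le C\mathcal R^{1/2}(E_z+E_{z'}).
$$

Put $\rho^z=r^{\pi(z)}$. Since $\|r\|_z\le C(1+|y-z|)\|r\|_y$, Lemma 4 gives

$$
\|\rho^{z+e_i}-\rho^z\|_z\le C\Delta_z,\qquad \Delta_z=\mathcal R^{1/2}D_z\sum_{|y-z|_\infty\le D_z}E_y.
$$

The vectors $b_z=\rho^z(nz)$ consequently satisfy

$$
|b_{z+e_i}-b_z-n(\nabla\rho^z)e_i|\le Cn\Delta_z. \tag{5.2}
$$

Let $\Lambda=\{|z|_\infty\le N+d+3\}$, and assume that $\mathcal H$ holds. Suppose that $z$ lies on the boundary of $\Lambda$, or just outside it. Then $u=\xi x$ on $B_{\pi(z)}(2)$. The rigid projection of $\xi x$ on a disc is its value at the centre, so $|b_z-n\xi z|\le Cnd|\xi|$.

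Sum the vectors in (5.2) over $\Lambda$. The differences telescope to $n|\Lambda|\xi e_i+O(nNd|\xi|)$. The matrices $\nabla\rho^z$ are skew-symmetric, so on taking symmetric parts we find

$$
|\Lambda||\xi|\le C\mathcal R^{1/2}\sum_ym_yE_y+CNd|\xi|.
$$

Only blocks with $|y|_\infty\le N+2d+3$ occur in this sum. For these,

$$
\sum_yE_y^2\le C\int_{\Omega\cap Q_M}Ae(u)\cdot e(u)\,dx+Cn^2Nd|\xi|^2.
$$

Apply the Cauchy inequality, take the infimum over $u$, and then take expectations. By (4.1),

$$
N^2|\xi|\,\mathbb P(\mathcal H)\le C\mathcal R^{1/2}N\big(\mathbb E\mu_M(\xi)+n^2Nd|\xi|^2\big)^{1/2}+CNd|\xi|.
$$

Dividing by $N^2$ and letting $N\to\infty$ gives $|\xi|\le C\mathcal R^{1/2}n(A_p\xi\cdot\xi)^{1/2}$. $\square$

Take $\kappa=\max\{5a/2,12/5\}$. By (1.1), $w_x^{-5/2}\le C(p-U_x)^{-\kappa}$ at open sites. Lemmas 5 and 6, with $\mathcal R=C\varepsilon^{-\kappa}$ and $n=K\varepsilon^{-4/3}$, prove the lower estimate in (1.3).

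## 6 Upper estimate for the energy

Since $A_p\le A$, it suffices to consider small $\varepsilon$. In this section and in the appendices, $n=\varepsilon^{-4/3}$.

### 6.1 Auxiliary notions

Fix a block $z$. A *cluster* is a connected component of the closed sites in $B_z(2)$. Given $\eta\in(0,1/4)$, a cluster is *large* if its diameter is at least $\eta n$.

An open site is a *contact* of two distinct clusters if it has a neighbour in each of them. The contact is *proper* if these two neighbours can be chosen not to be opposite. Lemma 2 applies to proper contacts.

A site is *$\delta$-weak* if $p-\delta<U_x\le p$. A site $x\in B_z(3/2)$ is *$(\delta,R)$-marked* if it is $\delta$-weak and $\mathcal F_\delta(x;1,R)$ holds.

Two estimates are proved in the appendices.

**Lemma 7.** *There is $c_0>0$ such that the following holds with probability tending to $1$ as $\varepsilon\to0$. Whenever two clusters, each with more than one site, have $q\ge\sqrt n$ contacts in $B_z(1)$, they have at least $c_0q$ proper contacts in $B_z(3/2)$.*

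**Lemma 8.** *Let $K\ge1$, $\theta\in(0,1]$ and $\zeta>0$. There are $r,\omega>0$ such that, for small $\varepsilon$, the following holds with probability at least $1-\zeta$. Any two $(K\varepsilon,\theta n)$-marked sites are at distance at least $rn$, and any three span a triangle of area at least $\omega n^2$.*

### 6.2 Chains of hinged clusters

**Lemma 9.** *There are constants $K_1,K_2,K_3,\eta,\omega>0$ such that, for small $\varepsilon$, the following hold together with probability at least $1-\alpha$.*

(a) *There is a circuit $\gamma_z$ in $F_z$ whose sites are closed or $K_1\varepsilon$-weak. Its weak sites are at mutual distance at least $2\eta n$.*

(b) *There are at most $K_3$ large clusters.*

(c) *If two large clusters have a $K_1\varepsilon$-weak contact in $B_z(1)$, then they have three $K_2\varepsilon$-weak proper contacts in $B_z(3/2)$ that span a triangle of area at least $\omega n^2$.*

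*Proof.* The constants are chosen in the order $K_1,\eta,K_3,K_2,\omega$. Each of the six exceptional events below is given probability at most $\alpha/6$.

*Step 1.* By (P1), for $K_1\ge2$ large, $F_z^0$ contains a $(p-K_1\varepsilon)$-closed circuit outside an exceptional event. Consider the circuits made of closed sites of $F_z$ and $K_1\varepsilon$-weak sites of $F_z^0$. Among them, choose $\gamma_z$ with the fewest weak sites.

Let $x$ be a weak site of $\gamma_z$. Lemma 3 applies with $O$ equal to the set of closed sites of $F_z$. The two crossings that avoid $\gamma_z\cup O$ are open within distance $n/10$ of $x$. Hence $x$ is $(K_1\varepsilon,n/10)$-marked. Lemma 8 supplies $\eta$ such that (a) holds outside a second exceptional event.

*Step 2.* Cover $B_z(2)$ by a bounded number of discs of radius $\theta_0\eta n$, where $\theta_0$ is a small absolute constant. Every large cluster meets one of these discs, and crosses the concentric annulus with radii $2\theta_0\eta n$ and $\eta n/3$.

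Closed crossings are no more likely at level $p$ than at level $1/2$. By (P3) and symmetry, their probability is at most $1/2$ when $\theta_0$ is small. The BK inequality shows that the expected number of disjoint closed crossings is at most $1$. The expected number of large clusters is thus bounded in terms of $\eta$, and (b) holds outside a third exceptional event.

*Step 3.* Exclude also the exceptional event of Lemma 7, and condition on the set of open sites. This determines the clusters and their contacts. Each open site is then $\delta$-weak independently, with probability $\delta/p\in[\delta,2\delta]$.

Put $\tau=\alpha/(12K_3^2)$, and consider two large clusters with $q$ contacts in $B_z(1)$.

If $q\le\tau/(K_1\varepsilon)$, the probability that one of these contacts is $K_1\varepsilon$-weak is at most $2\tau$.

Otherwise $q\ge\sqrt n$ for small $\varepsilon$, because $1/\varepsilon=n^{3/4}$. There are then at least $c_0\tau/(K_1\varepsilon)$ proper contacts in $B_z(3/2)$. The number of these that are $K_2\varepsilon$-weak is binomial, with mean at least $c_0\tau K_2/K_1$. For $K_2$ large, it is less than three with probability at most $2\tau$.

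There are at most $K_3^2$ pairs. Outside a fifth exceptional event, the three weak proper contacts required in (c) therefore exist.

*Step 4.* Let $x\in B_z(3/2)$ be a contact of two large clusters. Both clusters cross the annulus $\{1\le|y-x|\le\eta n/3\}$, and no closed path joins them there. By duality they are separated by two open crossings. The three contacts of Step 3 are thus $(K_2\varepsilon,\eta n/3)$-marked. Lemma 8 supplies $\omega$, outside a sixth exceptional event. $\square$

From now on a block is called good if (a)–(c) hold.

### 6.3 Proof of Theorem 1. Estimation of the average stress

Minimise the energy in (1.2) over the closure, in $L^2(\Omega\cap Q_M)$, of the admissible strains. Let $\sigma$ be the corresponding stress, extended by zero to the voids. Then $\operatorname{div}\sigma=0$ in $Q_M$, and

$$
\mu_M(\xi)=\int_{Q_M}\sigma\cdot\xi\,dx,\qquad \|\sigma\|_{L^2(Q_M)}^2\le C\mu_M(\xi)\le CM^2|\xi|^2. \tag{6.1}
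$$

There is an Airy function $\varphi\in H^2(Q_M)$ with

$$
\sigma_{11}=\partial_2^2\varphi,\qquad \sigma_{22}=\partial_1^2\varphi,\qquad \sigma_{12}=-\partial_1\partial_2\varphi.
$$

Its Hessian vanishes in the voids. Put $G=\nabla\varphi$, and for $|y|_\infty\le N-3$ define

$$
X_y^2=\sum_{\substack{x\in B_y(2)\\ x\ \text{is }K_2\varepsilon\text{-weak}}}w_x^{5/2}\|\sigma\|_{L^2(H_x)}^2.
$$

*Neighbouring blocks.* Let $z$ be good, and let $f,g$ be large clusters with a $K_1\varepsilon$-weak contact in $B_z(1)$. By (c) and Lemma 2, the affine function $\lambda_f-\lambda_g$ is bounded by $CX_z$ at three points. These points span a triangle of diameter at most $Cn$ and of area at least $\omega n^2/2$. Hence

$$
|\nabla\lambda_f-\nabla\lambda_g|\le CX_z/n. \tag{6.2}
$$

This step produces the factor $n^{-2}$ in the final estimate.

By (a), every maximal closed arc of $\gamma_z$ belongs to a large cluster. By (b), any two of these clusters are joined by a chain of at most $K_3$ pairs to which (6.2) applies. Let $g^z$ be the value of $G$ on the central void of one closed tile of $\gamma_z$. The value of $G$ on the central void of any other closed tile of $\gamma_z$ differs from $g^z$ by at most $CX_z/n$.

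Let $z'$ be a good neighbour of $z$, and let $x$ be a common site of $\gamma_z$ and $\gamma_{z'}$. If $x$ is closed, it provides a common value of $G$. If $x$ is weak, the closed arcs of the two circuits next to $x$ lie in large clusters of $B_z(2)$. These clusters either coincide or have $x$ as a contact, in which case (6.2) applies. In all cases,

$$
|g^z-g^{z'}|\le C(X_z+X_{z'})/n. \tag{6.3}
$$

*Summation over the plate.* Let $\Lambda=\{|z|_\infty\le N-d-4\}$, and assume that $\mathcal H$ holds. By (6.3) and Lemma 4,

$$
\sum_{z\in\Lambda}|g^{\pi(z+e_i)}-g^{\pi(z)}|\le\frac Cn\sum_ym_yX_y. \tag{6.4}
$$

Let $G_z$ be the mean of $G$ over $B_z(1/2)$. Since $G=g^{\pi(z)}$ on a disc of radius $1/3$ in $B_z(d+2)$, the Poincaré inequality gives

$$
|G_z-g^{\pi(z)}|\le Cnd\,\|\sigma\|_{L^2(B_z(d+2))}.
$$

For the $O(N)$ blocks along the boundary of $\Lambda$, the squares $B_z(d+2)$ have overlap $O(d)$. By (6.1), the sum of these errors is at most $Cn^2(Nd)^{3/2}|\xi|=o(N^2)$. After telescoping, (6.4) therefore yields

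$$
\Big|\sum_{z\in\Lambda}(G_{z+e_i}-G_z)\Big|\le\frac Cn\sum_ym_yX_y+o(N^2).
$$

The sum on the left equals $n^{-1}\int_{Q_M}\psi_i\,\partial_iG\,dx$, where $0\le\psi_i\le1$, and $\psi_i=1$ outside a boundary layer of width $O(nd)$. By (6.1), replacing $\psi_i$ by $1$ produces an error $o(N^2)$. The entries of $\nabla G$ are those of $\sigma$, up to order and sign. Thus, on $\mathcal H$,

$$
\mu_M(\xi)\le C|\xi|\sum_ym_yX_y+o(N^2),
$$

with a deterministic remainder. The complement of $\mathcal H$ contributes $o(N^2)$ to the expectation, and (4.1) gives

$$
\mathbb E\mu_M(\xi)\le C|\xi|N\Big(\mathbb E\sum_yX_y^2\Big)^{1/2}+o(N^2). \tag{6.5}
$$

Suppose that $\mathbb E\sum_yX_y^2\le C\vartheta\,\mathbb E\mu_M(\xi)$, with $\vartheta$ independent of $N$. Dividing (6.5) by $N^2$ and letting $N\to\infty$, we obtain

$$
A_p\xi\cdot\xi\le C\vartheta n^{-2}|\xi|^2=C\vartheta\,\varepsilon^{8/3}|\xi|^2. \tag{6.6}
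$$

*Two choices of $\vartheta$.* At a $K_2\varepsilon$-weak site, (1.1) gives $w_x\le C\varepsilon^a$. Hence $\vartheta=\varepsilon^{5a/2}$ is admissible.

For the second choice, give every open site a fresh independent label $U_x'$, uniform on $[0,p]$, and put $U'_x=U_x$ at closed sites. The new labels are again independent and uniform on $[0,1]$, and they define the same open set. Repeat the argument with weak sites and good blocks defined by $U'$, keeping the plate and $\sigma$ unchanged. This is permitted because Lemma 2 holds for every open tile.

Given the plate, an open site is now $K_2\varepsilon$-weak with probability at most $2K_2\varepsilon$. Since $w_x\le1$, the value $\vartheta=\varepsilon$ is admissible.

The two choices in (6.6) prove the upper estimate in (1.3). Together with Section 5, this completes the proof of Theorem 1. $\square$

## 7 Illustration: dependence on the law of the radii and comparison with conductivity

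### 7.1 Ligaments of width bounded below

Let $a=0$. For example, the central voids may take just two radii, with $w_x=\pm1/10$. This is the analogue of the lattice models considered in [4, 5].

**Corollary 1.** *If $a=0$, then*

$$
c\,\varepsilon^{40/9}|\xi|^2\le A_p\xi\cdot\xi\le C\varepsilon^{11/3}|\xi|^2.
$$

*Proof.* The upper estimate is contained in Theorem 1. Take $n=K\varepsilon^{-4/3}$ with $K$ large, so that $F_z$ contains an open circuit with probability at least $1-\alpha/2$. Let $\gamma$ be the innermost such circuit.

A site of $\gamma$ at distance $\rho$ from $B_z(0.6)$ has two disjoint open arms and one closed arm of length comparable with $\rho$. This follows from Lemma 3, with $O$ the set of open sites of $F_z$ inside $\gamma$. By (P4),

$$
\mathbb E|\gamma|\le Cn\sum_{1\le\rho\le n}\rho^{-2/3}\le Cn^{4/3}.
$$

Markov's inequality and Lemma 6, with $\mathcal R=Cn^{4/3}$, give $A_p\xi\cdot\xi\ge cn^{-10/3}|\xi|^2$. $\square$

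Since $40/9<31/6$, plates with two radii and plates with uniformly distributed radii have different critical behaviour. Their connectivity is nevertheless described by the same percolation model.

### 7.2 Conductivity of the same plate

Let $k_p$ be the effective conductivity matrix. It is defined as in (1.2), for scalar $u$, vectors $\xi$ and the energy density $|\nabla u|^2$.

**Corollary 2.** *For every $a\ge0$, the smallest eigenvalue of $k_p$ satisfies*

$$
\lambda_{\min}(k_p)\ge c\,\varepsilon^{\max\{a/2,\,12/5\}}.
$$

*Consequently $\|A_p\|/\lambda_{\min}(k_p)\le C\varepsilon^{19/15}$.*

*Proof.* In Lemma 1, replace rigid projections by mean values and Korn's inequality by the Poincaré inequality. The first estimate in (3.2) then gives the factor $w_x^{-1/4}$ in place of $w_x^{-5/4}$.

Lemma 5 provides circuits with $\sum_xw_x^{-1/2}\le\mathcal R=C\varepsilon^{-\max\{a/2,12/5\}}$. In the proof of Lemma 6 the quantities $b_z$ are now scalars, and (5.2) is replaced by $|b_{z+e_i}-b_z|\le C\Delta_z$. The same summation gives $k_p\xi\cdot\xi\ge c\mathcal R^{-1}|\xi|^2$.

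The last assertion follows from (1.3), since $11/3-12/5=19/15$. $\square$

## 8 Concluding remarks

The rate at which a randomly perforated plate loses its stiffness has been determined up to constant factors. The exponent $31/6$ is a sum of two contributions. The term $5/2$ comes from the bending of ligaments of width comparable with $p-p_c$. The term $8/3$ comes from lever arms of the order of the correlation length. The estimate holds for every strain, so the bulk and shear responses have the same exponent.

Three questions are not settled here. For $a<24/25$ only bounds are obtained, so the exact lattice exponent remains unknown. Voids with Poisson distributed centres are not covered, because the proof uses arm estimates for site percolation on the triangular lattice. Finally, no claim is made about clouds of spherical voids in three dimensions.

## Appendix A: Proof of Lemma 7

We may assume that $p\le3/4$. Fix two sites $y_f,y_g\in B_z(2)$, and consider the event that they belong to distinct clusters $f,g$.

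First reveal $g$ and the set $\partial g$ of its neighbours in $B_z(2)$, which are open. The other sites will be called *fresh*. They are independent, and each is closed with probability at least $1/4$. The cluster $f$ consists of fresh sites.

Call an edge of $\mathbb T$ *designated* if its ends are fresh and have a common neighbour in $\partial g\cap B_z(3/2)$. If both ends lie in $f$, that common neighbour is a contact with two neighbours in $f$. Such a contact is proper. Each contact arises in this way from at most six edges.

Suppose that $f$ has more than one site, and that $y\in f$ is a neighbour of a contact in $B_z(1)$. None of the six neighbours of $y$ lies in $g$, at least one lies in $\partial g$, and at least one lies in $f$. Going round $y$, we find consecutive neighbours of which one is in $\partial g$ and the other is fresh. Hence $y$ is an end of a designated edge. If there are $q$ contacts in $B_z(1)$, at least $q/12$ designated edges therefore meet $f$.

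Colour the edges of $\mathbb T$ with six colours, so that edges of the same colour are disjoint. For one colour, at least $q/72$ designated edges meet $f$.

Fix a colour and explore $f$ from $y_f$, examining one site adjacent to the discovered part at a time. Whenever the site to be revealed is an end of a designated edge of this colour, reveal both ends. Call this a *trial*, and call it successful if both ends are closed.

Given the past, each trial succeeds with probability at least $1/16$. After a success, both ends belong to $f$. Every designated edge of the chosen colour that meets $f$ gives a trial.

The probability that at least $k$ trials occur, with fewer than $k/32$ successes among the first $k$, is at most $e^{-ck}$. Sum this bound over $k\ge\sqrt n/72$, over the six colours, and over the $O(n^4)$ choices of $y_f,y_g$. The total tends to zero. Outside the resulting event, the number of proper contacts in $B_z(3/2)$ is at least $q/(72\cdot32\cdot6)$. $\square$

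## Appendix B: Proof of Lemma 8

The argument is a moment estimate of the kind used for pivotal points in [20]. Put $\delta=K\varepsilon=Kn^{-3/4}$ and $R=\theta n$, and let $r\le\theta/4$. Constants in this appendix may depend on $K$ and $\theta$.

Suppose that $x,y$ are marked and that $\rho=|x-y|\le rn$. Then both sites are $\delta$-weak, and the events

$$
\mathcal F_\delta(x;1,\rho/3),\qquad \mathcal F_\delta(y;1,\rho/3),\qquad \mathcal F_\delta(x;2\rho,R)
$$

hold. These five conditions concern disjoint sets of labels. By (P2), the expected number of such pairs is at most

$$
C\sum_{x\in B_z(3/2)}\ \sum_{0<|y-x|\le rn}\delta^2\rho^{-5/2}(\rho/R)^{5/4}
\le C\delta^2n^2R^{-5/4}(rn)^{3/4}\le Cr^{3/4}.
$$

Choose $r$ so that this is at most $\zeta/2$.

Three given sites at mutual distances at least $rn$ are all marked with probability at most $C\delta^3(rn)^{-15/4}$, again by independence and (P2). If they span an area less than $\omega n^2$, the third lies within distance $2\omega n/r$ of the line through the first two. There are at most $Cn^6(\omega/r+1/n)$ such triples.

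Since $\delta^3=K^3n^{-9/4}$, the expected number of marked triples of this kind is at most

$$
Cr^{-15/4}(\omega/r+1/n).
$$

This is less than $\zeta/2$ when $\omega$ is small and $n$ is large. $\square$
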